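\documentclass[12pt, reqno]{amsart}
\usepackage{fullpage}
\usepackage{amsfonts,amssymb,amsmath}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\pt}{\mathsf{t}}
\newcommand{\pb}{\mathsf{b}}
\newcommand{\pl}{\mathsf{l}}
\newcommand{\pr}{\mathsf{r}}
\newcommand{\pc}{\mathsf{c}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\area}{area}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title{Defining relations for the symplectic Cremona group and its quantum analogue}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In 1999, Artamonov and Cohn asked for defining relations for the automorphism group of the skew field of the quantum plane. We find such relations, together with a presentation of the group of birational maps of the plane which preserve $dx\wedge dy/xy$. In both cases the only relation which is not obvious is the pentagon identity. The proof lowers the orders of a $q$-difference equation and of the associated recurrence.
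\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic $0$, and let $q\in k^*$ be either $1$ or not a root of unity. The quantum torus $A_q$ is the $k$-algebra generated by $x^{\pm1},y^{\pm1}$ with $yx=qxy$, and $D_q$ is its skew field of fractions. We write $(X,Y)$ for the automorphism of $D_q$ which sends $x$ to $X$ and $y$ to $Y$. For example, non-zero rational functions $f,g$ give the \emph{elementary} automorphisms $(x,f(x)y)$ and $(g(y)x,y)$.

For $q\neq1$, let $\Gamma_q$ be the quotient of $\Aut_k(D_q)$ by the inner automorphisms. Let $\Gamma_1$ be the symplectic Cremona group, which consists of the automorphisms of $k(x,y)$ preserving $\omega=dx\wedge dy/xy$.

The automorphisms of $D_q$ were studied by Alev and Dumas~\cite{AD} as quantum Cremona transformations. In 1999, Artamonov and Cohn~\cite{AC} obtained the following decomposition.

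\begin{theorem}[Artamonov--Cohn]
For $q\ne1$, every endomorphism of $D_q$ is a product of elementary automorphisms, a power of $(x^{-1},y^{-1})$, and a conjugation by a Laurent series in $x$ with coefficients in $k(y)$.
\end{theorem}

They asked for a set of defining relations for the automorphism group. Fryer~\cite{Fryer} answered their other two questions by showing that these conjugations need be neither inner nor surjective. She left the description of the group open.

For $q=1$, Blanc~\cite{Blanc2} proved two conjectures of Usnich~\cite{Usnich}.

\begin{theorem}[Blanc]
\label{blanc}
For $k=\mathbb{C}$, the group $\Gamma_1$ is generated by $(k^*)^2$, $SL_2(\Z)$ and the map $P=(y,(1+y)/x)$ of order $5$. The subgroup generated by $SL_2(\Z)$ and $P$ is the quotient of $SL_2(\Z)*\langle P\rangle$ by one relation $PCP=I$, where $C$ and $I$ are explicit matrices of orders $3$ and $4$.
\end{theorem}

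This presentation covers only a finitely generated subgroup. The known presentations of the full Cremona group~\cite{Iskovskikh,Blanc1} pass through maps which do not preserve $\omega$. To our knowledge, no presentation of $\Gamma_q$ has been given for any $q$.

Our answer requires some notation. Let $\Lambda=k^*/q^{\Z}$. Up to powers of $q$, the monomials $cx^iy^j$ form the abelian group $\Lambda\times\Z^2$. It has an alternating form, vanishing on $\Lambda$, with $\langle x,y\rangle=1$. Let $M=\Lambda^2\rtimes SL_2(\Z)$ be the group of its automorphisms which fix $\Lambda$ pointwise and preserve the form. A monomial is \emph{primitive} if $\gcd(i,j)=1$. For $m$ primitive, let $s(m)\in M$ be the map $w\mapsto wm^{\langle m,w\rangle}$. Finally let
$$[x]=(x,(1+x)y),\qquad [m]=g[x]g^{-1},$$
where $g$ is any monomial automorphism of determinant $1$ with $g(x)=m$. For $q\neq1$, the map $[m]$ is conjugation by $(-m;q)_\infty$, where $(a;q)_n=\prod_{j=0}^{n-1}(1-aq^j)$.

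\begin{theorem}
\label{main}
The group $\Gamma_q$ has the following presentation. The generators are the elements of $M$ and the $[m]$, for $m\in\Lambda\times\Z^2$ primitive. The relations are those of $M$, together with
\begin{align}
g[m]g^{-1}&=[g(m)] &&(g\in M),\tag{R1}\label{R1}\\
[m][cm]&=[cm][m] &&(c\in\Lambda),\tag{R2}\label{R2}\\
[m][m^{-1}]&=s(m),\tag{R3}\label{R3}\\
[m][m']&=[m'][mm'][m] &&(\langle m,m'\rangle=1).\tag{R4}\label{R4}
\end{align}
\end{theorem}

Relation~\eqref{R4} is the pentagon identity of the quantum dilogarithm~\cite{FK}. If $\Lambda$ is replaced by the trivial group, the presentation is equivalent to that of Theorem~\ref{blanc}.

Belov-Kanel and Kontsevich~\cite{BK} predicted a homomorphism from $\Gamma_1$ to $\Gamma_q$. Part (i) below gives its kernel, and part (iii) solves the problem of Artamonov and Cohn.

\begin{corollary}
\label{cor}
Let $q\neq1$.
\begin{enumerate}
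\item[(i)] $\Gamma_q$ is the quotient of $\Gamma_1$ by the normal closure of the single map $(qx,y)$.
\item[(ii)] For $k=\mathbb{C}$, the isomorphism class of $\Gamma_q$ does not depend on $q$.
\item[(iii)] $\Aut_k(D_q)$ is presented by the inner automorphisms $c_z$, the monomial automorphisms and the $[m]$, for primitive monomials $m\in A_q$, subject to the following relations: those of $D_q^*/k^*$ and of the monomial group; $\varphi c_z\varphi^{-1}=c_{\varphi(z)}$ for each generator $\varphi$; $c_x=(x,q^{-1}y)$ and $c_y=(qx,y)$; $[x][qx^{-1}]=(x,xy)$; and \eqref{R1}, \eqref{R2}, \eqref{R4}.
\end{enumerate}
\end{corollary}

Our method comes from Dousse's generalisation of a theorem of Andrews to overpartitions~\cite{Dousse}. She lowers the order of a $q$-difference equation by multiplying the unknown function by an infinite product, passing to the recurrence on its coefficients, and dividing these by a finite product. If $y$ acts by $F(x)\mapsto F(qx)$, these two operations are exactly the two kinds of elementary automorphisms. We apply them to the equation $XF=\lambda F$, where $(X,Y)\in\Gamma_q$, and show that any two ways of lowering its orders differ by \eqref{R1}--\eqref{R4}.

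Reductions of this kind also appear in Katz's algorithm~\cite{Katz} and in the $q$-middle convolution of Sakai and Yamaguchi~\cite{SY}. The number $I(F,E)$ used below is a variant of their rigidity index and of the intersection pairing of Rains~\cite{Rains}. The removal of peaks from a word follows Iskovskikh~\cite{Iskovskikh} and Blanc~\cite{Blanc1}.

Section~2 derives some identities from the relations. Section~3 describes the equation $XF=\lambda F$. Section~4 proves Theorem~\ref{main} by induction on the sum of the orders of the equation and of the recurrence.

\section{The identities satisfied by the elementary automorphisms}

Let $\G$ be the abstract group presented in Theorem~\ref{main}. Relations \eqref{R1} and \eqref{R2} clearly hold in $\Gamma_q$. In $\Aut_k(D_q)$ we have
$$[qx^{-1}]=(x,(1+x^{-1})^{-1}y),\quad [y]=(x(1+y)^{-1},y),\quad [xy]=(x(1+xy)^{-1},(1+xy)y).$$
The first formula gives \eqref{R3}. The other two show that $[x][y]$ and $[y][xy][x]$ both equal $(x(1+y+xy)^{-1},(1+x)y)$, which gives \eqref{R4}. Thus there is a homomorphism $\pi:\G\to\Gamma_q$.

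Let $T=\Lambda^2\subset M$, let $\rho=(y,x^{-1})$, and let $N=\langle T,\rho\rangle$. For $f=\gamma x^e\prod(1+c_ix)^{n_i}$, put
$$V_f=(x,\gamma x^ey)\prod[c_ix]^{n_i}\in\G.$$
By \eqref{R1} and \eqref{R2}, $f\mapsto V_f$ is a homomorphism, and it kills every quotient $z(x)/z(qx)$. Its image $J$ is normalised by $T$, and also by $\rho^2$ because of \eqref{R3}.

Consider the points of $(\Lambda\cup\{0,\infty\})^2$ on the four \emph{sides} of a square: bottom ($y=0$), top ($y=\infty$), left ($x=0$) and right ($x=\infty$). Each side contains its two corners. Let $\pt$ be on the top and $\pb$ on the bottom, with $x(\pt)\ne x(\pb)$. The \emph{vertical move} with \emph{base points} $\pt,\pb$ is $V(\pt,\pb)=V_f$, where $f$ has degree one, a zero at $x(\pt)$ and a pole at $x(\pb)$. It is defined up to a factor in $T$. If $x(\pt)=x(\pb)$, we set $V(\pt,\pb)=1$ and do not call it a move.

The \emph{horizontal moves} are the conjugates of these by $\rho$. For $\pl$ on the left and $\pr$ on the right, $H(\pl,\pr)$ lifts $(g(y)x,y)$, where $g$ has a zero at $y(\pr)$ and a pole at $y(\pl)$. A move is \emph{monomial} if both of its base points are corners.

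If $p$ is on the left or right side and is not a base point of the move $V=V_f$, put
$$p^V=\big(x(p),\,f(x(p))\,y(p)\big).$$
The product $0\cdot\infty$ does not occur here. We define $p^H$ in the same way for $p$ on the top or bottom.

All symmetries of the square act on $\G$ and permute the moves according to their base points. Rotations act by conjugation. A reflection $\sigma$ acts by conjugation on $M$ and by $[m]\mapsto[\sigma(m)]^{-1}$, which preserves \eqref{R1}--\eqref{R4}.

\begin{lemma}
In $\G$ we have
\begin{equation}
\label{five}
s(x)s(y)s(x)=\rho^{-1},\qquad [x][y][x^{-1}][y^{-1}][x]=\rho^{-1}.
\end{equation}
\end{lemma}
\begin{proof}
The first identity is a computation in $M$. For the second, use $[y][x^{-1}]=[x^{-1}][x^{-1}y][y]$, then \eqref{R3} and \eqref{R1}. The product becomes
$$s(x)[x^{-1}y]s(y)[x]=s(x)[x^{-1}y][xy^{-1}]s(y)=s(x)s(x^{-1}y)s(y)=\rho^{-1}.$$
\end{proof}

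The next identity is a form of the star--triangle relation which underlies Heine's transformation.

\begin{lemma}
\label{hexagon}
Let $V=V(\pt,\pb)$ and $H=H(\pl,\pr)$ be non-monomial moves with no common base point. Put $H'=H(\pl^V,\pr^V)$ and $V'=V(\pt^H,\pb^H)$. Then, up to a factor in $T$,
$$(VH')^{-1}HV'=V''H''$$
for a vertical move $V''$ and a horizontal move $H''$.
\end{lemma}
\begin{proof}
After reflections we may write $V=[ax][bx]^{-1}$ and $H=[dy][cy]^{-1}$, where $a\ne b$ and $c\neq d$ lie in $\Lambda\cup\{0\}$ and $[0]=1$. The corner $(\infty,\infty)$ is not a common base point, so $a$ and $c$ are not both zero. By \eqref{R4}, for all $u,u',w\in\Lambda\cup\{0\}$,
$$[wy]^{-1}[ux][u'x]^{-1}[wy]=[uwxy][ux][u'x]^{-1}[u'wxy]^{-1}.$$
Suppose that $a,c\neq0$, and put $a'=ad/c$, $c'=bc/a$. Then $H'=[dy][c'y]^{-1}$ and $V'=[a'x][bx]^{-1}$. Three applications of the last formula, together with \eqref{R2}, give
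\begin{align*}
(VH')^{-1}HV'&=[c'y]\big([dy]^{-1}[bx][ax]^{-1}[dy]\big)\big([cy]^{-1}[a'x][bx]^{-1}[cy]\big)[cy]^{-1}\\
&=[c'y]\big([bdxy][a'x][ax]^{-1}[bcxy]^{-1}\big)[cy]^{-1}\\
&=[a'x][ax]^{-1}\cdot[c'y][cy]^{-1}.
\end{align*}

Otherwise we may assume that $c=0$, by exchanging $x$ and $y$. If $b\neq0$, the reflection $x\mapsto x^{-1}$ leads back to the first case. If $b=0$, we rescale so that $V=[x]$ and $H=[y]$. Then $H'=[y]$, $V'=s(x)$, and
$$[y]^{-1}[x]^{-1}[y]s(x)=[x]^{-1}[xy]^{-1}s(x)=V_{x/(1+x)}\cdot[y]^{-1}.$$
\end{proof}

\begin{lemma}
\label{JN}
If $g\in JN$ and $\pi(g)=1$, then $g=1$.
\end{lemma}
\begin{proof}
Write $g=V_f\nu$ with $\nu\in N$. The monomial $\nu^{-1}(x)$ is conjugate to $x$ in $D_q$. Comparing leading terms in $k((x))((y))$ shows that it lies in $q^{\Z}x$. Hence $\nu\in J$, and we may assume that $g=V_f$. If $q=1$, then $f=1$. If $q\ne1$, then $(x,f(x)y)$ is conjugation by an element $z$ which commutes with $x$. Expansion in powers of $y$ shows that the centraliser of $x$ is $k(x)$. So $f=z(x)/z(qx)$, and $V_f=1$.
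\end{proof}

\section{The $q$-difference equation attached to a coordinate}

A \emph{coordinate} is an element $X=\varphi(x)$, where $\varphi$ represents an element of $\Gamma_q$. We consider coordinates up to conjugation in $D_q$. The group $\G$ acts on them on the right by $X^g=\pi(g)^{-1}(X)$.

A \emph{direction} is a primitive linear form $v$ on $\Z^2$, which we also apply to monomials. A \emph{point of direction} $v$ is a value in $\Lambda$ assigned to a primitive monomial $m$ with $v(m)=0$. For the four axis directions, these are the points of the square other than its corners.

Let $\Delta$ be a convex lattice polygon, possibly a segment, and let $\ell_v$ be the lattice length of the face on which $v$ is minimal. We use two polygons circumscribed about $\Delta$: the rectangle given by the axis directions, and the pentagon obtained by adding a \emph{diagonal} side of direction $(-1,-1)$. Sides of length zero are allowed. The points of a side are the points of its direction and its two corners. The corner between consecutive sides $v,v'$ has \emph{multiplicity}
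\begin{equation}
\label{corner}
\mu=\min_\Delta(v+v')-\min_\Delta v-\min_\Delta v'=\sum_{i,j\geq1}\min(i,j)\,\ell_{iv+jv'},
\end{equation}
where the sum is over coprime $i,j$. The length of the side $v$ is $\ell_v$ plus the sums $\sum j\,\ell_{iv+jv'}$ for its two neighbours $v'$.

The aim of this section is the following statement, in which $\lambda$ is transcendental over $k$.

\begin{proposition}
\label{data}
To each coordinate $X$ one can attach a polygon $\Delta$, up to translation, and multiplicities $\mu(p)\in\mathbb{N}$ for the points of all directions, with the properties below. Let $n=n(X)$ and $n'=n'(X)$ be the vertical and horizontal extents of $\Delta$.
\begin{enumerate}
\item[(a)] For $g\in M$, the data of $X^g$ are those of $X$ read in the variables $g(x),g(y)$. For $c\in k^*$, the data of $cX^{\pm1}$ are those of $X$.
\item[(b)] For $V=V(\pt,\pb)$, we have $n(X^V)=n$ and
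$$n'(X^V)\le n+n'-\mu(\pt)-\mu(\pb),$$
with equality if $x(\pt)\neq x(\pb)$.
\item[(c)] Let $\gamma x^e$ be the leading term of $f$ at $0$ (resp.\ $\infty$). Then $X^{V_f}$ and $X^{(x,\gamma x^ey)}$ have the same lengths $\ell_v$ and multiplicities in all directions with $v(x)>0$ (resp.\ $v(x)<0$).
\item[(d)] There are two distinct directions $v_1,v_2$ with the following property. Put $\ell'_v=\ell_v-1$ for $v=v_1,v_2$, and $\ell'_v=\ell_v$ otherwise. Then the multiplicities in direction $v$ have sum at most $\ell'_v$, their maximum $\mu_v$ is positive if $\ell'_v>0$, and
$$2\area(\Delta)\le\sum_v\mu_v\ell'_v.$$
\item[(e)] Let $X=a^{-1}b$ with $a,b\in A_q$, and suppose that the Newton polygon of $b-\lambda a$ lies in a unit square. If it is the whole square, suppose that the roots of its top and bottom edges differ modulo $q^\Z$. Then $\Delta$ is this polygon. The roots in $k$ of its edges have multiplicity $1$, and the other points of all directions have multiplicity $0$.
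\end{enumerate}
\end{proposition}

By rotation, (b) and (c) have horizontal versions. From \eqref{corner} and (d) we also get:
\begin{equation}
\label{side}
\text{the multiplicities of the points of a side sum to at most its length.}
\end{equation}

\begin{proof}[Proof for $q=1$]
Let $C$ be the curve $X=\lambda$ and $\Delta$ its Newton polygon. Let $\mu(p)$ be the multiplicity of $C$ at the $k$-point $p$ of a toric boundary divisor. Then \eqref{corner} is the multiplicity of $C$ at a torus fixed point, and $n,n'$ are the degrees of $x,y$ on $C$.

Parts (a) and (e) are clear. For (b), intersect $C$ on $\mathbb{P}^1\times\mathbb{P}^1$ with a general curve $f(x)y=\mathrm{const}$, or with the fibre through $\pt$ and $\pb$ if there is one. For (c), note that if $f(0)=1$, then $(x,f(x)y)$ is a local isomorphism fixing each point of direction $v$ with $v(x)>0$.

For (d), complete $X$ to $(X,Y)\in\Gamma_1$, and take a smooth toric surface on which $C$ avoids the fixed points. Over such a surface, the divisors along which $\omega$ has a pole are exactly the toric ones. Among them, $X$ is non-constant only on $Y=0$ and $Y=\infty$, where it has degree one. These give $v_1$ and $v_2$.

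Blowing up a point off the polar divisor of $\omega$ produces a curve on which $\omega$ vanishes, and so does every further blow-up above it. In a minimal resolution of the map $(X,Y)$ to $\mathbb{P}^1\times\mathbb{P}^1$, the last such curve would not be contracted. This is impossible, as $\omega$ has no zeros there. So all base points of the pencil lie on strict transforms of boundary divisors. Those in direction $v$ have multiplicities at most $\mu_v$, with sum at most $\ell'_v$. The squares of all the multiplicities sum to $C^2=2\area(\Delta)$.
\end{proof}

For the rest of this section $q\ne1$, and we prepare the proof with three lemmas. Let $\Omega\supset k$ be an uncountable algebraically closed field containing algebraically independent elements $\lambda,\lambda'$. Put $A=\Omega\otimes_kA_q$ and $B=\Omega\otimes_kD_q$.

The ring $A$ is a simple hereditary Noetherian domain whose proper cyclic modules have finite length~\cite{MP}. Hence $F\mapsto F^*=\Ext^1_A(F,A)$ is a duality between left and right modules of finite length, and
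$$\Ext^1_A(F,-)=F^*\otimes_A-,\qquad \Tor_1^A(-,F)=\Hom_A(F^*,-).$$
Simple modules have endomorphism ring $\Omega$, because they have countable dimension.

Let $F=A/L$ be simple. If $x$ has an eigenvector in $F$, then $F\cong A/A(x-c)$. Otherwise $L$ generates a proper left ideal of the principal ideal domain $\Omega(x)[y^{\pm1}]$. Choose a generator $P\in L$ of this ideal. The kernel of $A/AP\to F$ then has only composition factors $A/A(x-c)$. So an additive statement about modules of finite length need only be checked on the modules $A/AP$.

We now recall the local theory (compare~\cite{Sabbah}). Given a direction $v$, choose monomials $m,t$ with $m$ primitive, $v(m)=0$ and $v(t)=1$. The ring $\hat A_v=\Omega[m^{\pm1}]((t))$ is torsion-free, hence flat, over $A$. Write $P=t^j(p(m)+t(\cdots))$, where $p\neq0$ is the \emph{edge polynomial}. Division by $P$ shows that $\hat A_v/\hat A_vP$ has an $\Omega[[t]]$-lattice stable under $m^{\pm1}$, with reduction $\Omega[m^{\pm1}]/(p)$. Thus $\hat A_v\otimes_AF$ is a regular singular $q$-difference module over $\Omega((t))$ whenever $F$ has finite length.

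Fix representatives of $\Omega^*/q^\Z$. By the formal classification~\cite[Chapter~12]{PS}, $U\mapsto U((t))$ is an equivalence from finite-dimensional $\Omega[m^{\pm1}]$-modules with eigenvalues among these representatives to regular singular modules. We write $\hat A_v\otimes_AF=F_v((t))$. The functor $F\mapsto F_v$ is exact. For $F=A/AP$, the eigenvalues of $F_v$ are the roots of $p$ modulo $q^\Z$.

By additivity, there is a polygon $\Delta(F)$ with $\ell_v=\dim F_v$ for all $v$. It is additive for Minkowski sums, it is the Newton polygon of $P$ when $F=A/AP$, and its vertical extent is the dimension of $\Omega(x)\otimes F$ over $\Omega(x)$. Thus its vertical extent is the order of the $q$-difference equation, and its horizontal extent is the order of the recurrence. We write $\Delta\cdot\Delta'=\area(\Delta+\Delta')-\area(\Delta)-\area(\Delta')$.

\begin{lemma}
\label{euler}
For $F,E$ of finite length, $\Hom(F,E)$ and $\Ext^1(F,E)$ have finite dimension, and
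$$\dim\Ext^1(F,E)-\dim\Hom(F,E)=\Delta(F)\cdot\Delta(E).$$
\end{lemma}
\begin{proof}
We may take $F=A/AP$ and $E=A/AP'$. The two spaces are then $H^1$ and $H^2$ of the Koszul complex $A\to A^2\to A$ of left multiplication by $P$ and right multiplication by $P'$, and $H^0=0$.

Let $\Pi$ be a lattice polygon with $0$ in its interior, whose normal fan is unimodular and contains the edge directions of $P$ and $P'$. The elements supported in $j\Pi$, $j\Pi+\Delta(F)$, $j\Pi+\Delta(E)$ and $j\Pi+\Delta(F)+\Delta(E)$ form a subcomplex. By Pick's formula its Euler characteristic is $\Delta(F)\cdot\Delta(E)$.

Pass from $j\Pi$ to $(j+1)\Pi$ by moving one edge by one lattice step at a time. For large $j$ the fan does not change. Each successive quotient is the Sylvester complex of two edge polynomials $p(m)$ and $p'(q^im)$, with $|i|$ large. These are coprime, as $q$ is not a root of unity. So the quotients are exact, and the subcomplex computes the cohomology for large $j$.
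\end{proof}

Let $F,E$ be simple $A$-modules, and let $Q=\Hom_\Omega(F^*,\Omega)$. We regard the bimodule $F\otimes_\Omega F^*$ as a space of linear maps from $Q$ to $F$. A derivation $\theta:A\to F\otimes_\Omega F^*$ induces a map
\begin{equation}
\label{beta}
\Hom_A(E,Q)\to\Ext^1_A(E,F),
\end{equation}
which sends $w$ to the class of the cocycle $a\mapsto\theta(a)w$. Let $I(F,E)$ be the largest rank of \eqref{beta} as $\theta$ varies. The source of \eqref{beta} is the dual of $F^*\otimes_AE=\Ext^1_A(F,E)$, and inner derivations induce zero.

Hochschild homology and cohomology of $A$ are those of $\Z^2$ acting by conjugation. Poincar\'e duality for $\Z^2$ therefore gives natural isomorphisms
\begin{equation}
\label{HH}
HH^1(A,U\otimes_\Omega U')\cong HH_1(A,U\otimes_\Omega U')=\Tor_1^A(U',U)
\end{equation}
for a left module $U$ and a right module $U'$. In particular $HH^1(A,F\otimes F^*)=\End(F^*)=\Omega$. So every non-inner $\theta$ computes $I(F,E)$. We construct one in the manner of Tate's residue~\cite{Tate}.

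\begin{lemma}
\label{formula}
For simple modules $F$ and $E$,
$$I(F,E)=\Delta(F)\cdot\Delta(E)+2\dim\Hom(F,E)-\sum_v\dim\Hom(E_v,F_v).$$
\end{lemma}
\begin{proof}
Let $F$ be a quotient of $A/AP$, and choose $\Pi$ as in the previous proof. Let $\bar A$ be the bimodule of all formal sums of monomials. For an edge direction $v$ of $\Pi$, let $\bar A_v$ consist of the sums on whose support $v$ is bounded below. For consecutive directions, put $\bar A_{vv'}=\bar A_v\cap\bar A_{v'}$. The diagonal, difference and sum maps give a complex of Brianchon--Gram type,
$$0\to A\to\bigoplus\bar A_{vv'}\to\bigoplus\bar A_v\to\bar A\to0.$$
To see that it is exact, restrict the supports to $j\Pi$ and its tangent cones and half-planes, and consider one lattice point. The half-planes containing it form either the whole cycle or a non-empty interval. In both cases the resulting complex is exact.

Each $\bar A_{vv'}$ is a domain in which $P$ is a unit, so its $\Tor$ groups with $F$ vanish. Moreover $\bar A_v$ is the quotient of $\Omega((m))((t))\oplus\Omega((m^{-1}))((t))$ by $\hat A_v$. These two summands are skew fields, so $\Tor_1(\bar A_v,F)=F_v((t))$. Finally, the constant term identifies $\bar A$ with the dual of $A$, so $\Tor_1(\bar A,F)=Q$. We obtain an exact sequence of left modules
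\begin{equation}
\label{adelic}
0\to F\to\bigoplus_vF_v((t))\xrightarrow{\ \sigma\ }Q\to0.
\end{equation}
Apply $\Hom_A(E,-)$. By Lemma~\ref{euler}, the rank of the connecting map is the right-hand side of the desired formula. It remains to show that this map is \eqref{beta} for a non-inner $\theta$.

Write $F^*=A/L$. Then $Q$ and $F_v((t))$ are the spaces of $w$ with $wL=0$ in $\bar A$ and $\bar A_v$ respectively. Let $W_j\subset\bigoplus F_v((t))$ consist of the tuples supported in the half-planes of $j\Pi$. For coefficientwise convergence, with $\Omega$ discrete, $Q$ and $W_j$ are linearly compact and $\sigma$ is continuous on $W_j$.

The closed subspaces $\sigma(W_j)$ cover $Q$. By Baire's theorem one of them is open, hence of finite codimension. So $\sigma(W_j)=Q$ for large $j$, and we choose a continuous linear section $\tau:Q\to W_j$. Each $W_i\cap F$ is linearly compact and has countable dimension, so it has finite dimension. The map $\theta(a)=a\tau-\tau a$ sends $Q$ continuously into some $W_i\cap F$. It therefore lies in $F\otimes F^*$. By construction, $\theta$ is a derivation which induces the connecting map.

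If $\theta$ were inner, we could correct $\tau$ by an element of $F\otimes F^*$ to get an $A$-linear section with image in some $W_i$. But $W_i$ contains no non-zero submodule.
\end{proof}

The ring $B$ is the Ore localisation of $A$ at $A_q\setminus\{0\}$. Call a simple $A$-module $F$ \emph{moving} if $BF=B\otimes_AF$ is non-zero. In that case $F$ is torsion-free for this Ore set, $BF$ is a simple $B$-module, and $BF/F$ is torsion. So $F$ is the only simple $A$-submodule of $BF$. The definition of $I$ makes sense over $B$, where it is invariant under twisting by $\Aut_k(D_q)$.

\begin{lemma}
\label{invariance}
If $F$ and $E$ are moving, then $I(F,E)=I(BF,BE)$.
\end{lemma}
\begin{proof}
The module $BF$ is not projective, so $F^*B=\Ext^1_B(BF,B)$ is non-zero and $F^*$ is moving. A derivation from $A$ to a $B$-bimodule extends uniquely to $B$. By \eqref{HH},
$$HH^1(B,BF\otimes F^*B)=\Tor_1^A(F^*B,F)=\Hom_A(F^*,F^*B)=\End(F^*).$$
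So both numbers are computed by the same derivation.

A moving module has no non-zero map to a torsion module. Hence $\Ext^1_A(E,F)$ injects into $\Ext^1_A(E,BF)=\Ext^1_B(BE,BF)$, and likewise with $E$ and $F$ exchanged. The map \eqref{beta} over $B$ is thus the map over $A$, preceded by a surjection and followed by an injection.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{data} for $q\ne1$]
The module $A/A(x-\lambda)$ is moving. Indeed, its localisation is $\Omega\otimes_{k(\lambda)}D_q$, where $\lambda$ acts by right multiplication by $x$. Hence $B/B(X-\lambda)$ is simple for every coordinate $X=a^{-1}b$. The image in it of $A/A(b-\lambda a)$ is non-zero and has finite length, so it contains a moving module $F=F(X,\lambda)$. Conjugating $X$ does not change $F$. Let $\Delta=\Delta(F)$, and let $\mu(p)$ be the dimension of the eigenspace of $F_v$ for the value $p$. By Lemma~\ref{invariance}, $I$ is unchanged when one automorphism is applied to both coordinates.

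(a) The first claim is clear. Replacing $X$ by $cX^{\pm1}$ amounts to applying an automorphism of $\Omega$ over $k$.

(e) A simple module of vertical extent zero is $A/A(x-c)$, whose polygon is a horizontal segment. So if $A/A(b-\lambda a)$ is not simple, its polygon is the square and it has a factor $A/A(x-c)$. Then $c$ is a root of both the top and the bottom edge, which is excluded. Thus $F=A/A(b-\lambda a)$.

(d) The eigenvalues of $F_v$ are among the roots of the edge polynomial of $b-\lambda a$. These lie in $k$ unless $v(a)=v(b)$. In that case expand $X=X_0(m)+\cdots$ and $Y=Y_0(m)t^e+\cdots$ in $k(m)((t))$, where $(X,Y)$ is an automorphism. The relation $YX=qXY$ gives $X_0(q^{\pm e}m)=qX_0(m)$. This forces $X_0=\gamma m^{\pm1}$ with $\gamma\in k^*$. So $F_v$ has at most one eigenvalue outside $k$. It is simple, and equal to $(\lambda/\gamma)^{\pm1}$.

Let $F_v^0$ be the part of $F_v$ with eigenvalues in $k$, and let $r$ be the number of $v$ with $F_v\neq F_v^0$. The module $F'=F(X,\lambda')$ is a Galois conjugate of $F$, so it has the same polygon and the same parts $F_v^0$. For $X=x$, Lemma~\ref{formula} gives $I(F',F)=I(F,F)=0$. The same then holds for every $X$, that is,
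$$2\area(\Delta)=\sum_v\dim\End(F_v^0),\qquad 2\area(\Delta)+2=\sum_v\dim\End(F_v^0)+r.$$
Hence $r=2$ and $\ell'_v=\dim F_v^0$. As $F_v^0$ has $\mu_v$ generators, $\dim\End(F_v^0)\le\mu_v\ell'_v$.

(b) Lemma~\ref{formula} gives $n=I(F(x,\lambda'),F)$ and $n'=I(F(y,\lambda'),F)$. So for $V=V_f$ we have $n(X^V)=n$ and $n'(X^V)=I(E,F)$, where $E=F(f(x)y,\lambda')$.

If $x(\pt)\ne x(\pb)$, then $E$ is described by (e). Its polygon is the convex hull of the vertices of the unit square other than those corners which are base points. Therefore $\Delta(E)\cdot\Delta$ is $n+n'$ minus the multiplicities of these corners. The eigenvalues of $E$ in $k$ are the remaining base points, and its other eigenvalues involve $\lambda'$. Lemma~\ref{formula} gives the equality.

If $x(\pt)=x(\pb)=c\in\Lambda$, then $n-\mu(\pt)-\mu(\pb)=I(A/A(x-c),F)\geq0$. For $c=0,\infty$, use \eqref{side}.

(c) By (a), we may assume that $f(0)=1$ and $v(x)>0$. The ring $R=\Omega\otimes k(x)[y^{\pm1}]$ lies in both $B$ and $\hat A_v$, and is stable under $(x,f(x)y)$. We have $F_v((t))=\hat A_v\otimes_RRF$, where $RF$ is the only simple $R$-submodule of $BF$. Now $f=z(x)/z(qx)$ for a power series $z$ with $z(0)=1$. So the automorphism becomes inner in $\hat A_v$, and it does not change $F_v$.
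\end{proof}

\section{Finding the relations by induction on the height}

The \emph{height} of a coordinate is $h=n+n'$. The \emph{gain} of a move $w$ is $h(X)-h(X^w)$. By Proposition~\ref{data}(b), the gains of $V(\pt,\pb)$ and $H(\pl,\pr)$ are
$$\alpha=\mu(\pt)+\mu(\pb)-n,\qquad\beta=\mu(\pl)+\mu(\pr)-n'.$$
We place $\Delta$ in $[0,n']\times[0,n]$. The first lemma plays the role of Noether's inequality.

\begin{lemma}
\label{noether}
Consider the circumscribed rectangle or pentagon. Let $O\in\Z^2$, and put $e_v=v(O)-\min_\Delta v$. Suppose that $e_v\geq\mu(p)$ for every side $v$ and every point $p$ of that side. Then two distinct sides have $e_v=0$ and length $1$.
\end{lemma}
\begin{proof}
Let $u=iv+jv'$ lie strictly between consecutive sides, say with $1\le i\le j$, and let $\mu$ be the multiplicity of their corner. Translate so that $\min_\Delta v=\min_\Delta v'=0$. Some point of $\Delta$ has $v+v'=\mu$, so $\min_\Delta u\le j\mu$. As $v(O),v'(O)\ge\mu$, we get $e_u\geq i\mu$. On the face of direction $u$ we have $0\le v'\le\mu$, so $\ell_u\le\mu$. Hence $e_u\ge\ell_u\geq\mu_u$.

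Thus $e_v\geq\mu_v$ in every direction. Since $\sum e_v\ell_v=2\area(\Delta)$, Proposition~\ref{data}(d) gives
$$2\area(\Delta)\le\sum_ve_v\ell'_v=2\area(\Delta)-e_{v_1}-e_{v_2}.$$
So $e_{v_1}=e_{v_2}=0$. As $\ell_{v_1},\ell_{v_2}\geq1$, both directions are sides. All multiplicities on these sides vanish, including those of the corners. Their lengths are therefore $\ell'_{v_i}+1=1$.
\end{proof}

\begin{lemma}
\label{transport}
Let $V$ be a vertical move, and let $p$ be a point of the left or right side which is not a base point. If this side contains no base point, the multiplicity of $p^V$ for $X^V$ is $\mu(p)$. If it contains a base point $p_0$, that multiplicity is $n-\mu(p_0)\geq\mu(p)$.
\end{lemma}
\begin{proof}
By Proposition~\ref{data}(c) and \eqref{corner}, we may replace $V$ by its leading term on this side. This settles the first case. In the second, by symmetry, $V=(x,xy)$, $p_0=(0,\infty)$ and $p^V=(0,0)$. In the old variables, the new corner lies between the directions $(1,-1)$ and $(0,1)$. Its multiplicity is $-\min_\Delta(i-j)=n-\mu(p_0)$, where $(i,j)$ runs over $\Delta$. The inequality is \eqref{side}.
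\end{proof}

In the situation of Lemma~\ref{hexagon}, it follows from Proposition~\ref{data}(b) that
\begin{equation}
\label{estimate}
n(X^{VH'})\le n-\alpha-\beta,\qquad n'(X^{HV'})\le n'-\alpha-\beta,
\end{equation}
whatever the signs of the gains. Moreover $X^{VH'V''}$ has the same $n$ as $X^{VH'}$ and the same $n'$ as $X^{HV'}$.

Consider the graph with vertex set $\G/N$, in which $gN$ is joined to $gwN$ for every move $w$. It is well defined because $N$ permutes the moves by conjugation. It is connected because $N$, $s(x)$ and $[x]$ generate $\G$. Given $X$, the vertex $gN$ has height $h(X^g)$. We denote vertices by representatives. Two moves $w,w'$ are \emph{linked} if some path from $w$ to $w'$ has all its interior vertices of height less than $h(X)$. Two moves linked to a common move of positive gain are linked to each other.

The following lemma is the induction step.

\begin{lemma}
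\label{peak}
If $h=h(X)\geq3$, then any two moves whose gains are non-negative and not both zero are linked.
\end{lemma}
\begin{proof}
\emph{Case 1: the moves are parallel}, say $V(\pt,\pb)$ and $V(\pt',\pb')$. If $\pt=\pt'$ or $\pb=\pb'$, their vertices are equal or adjacent. Otherwise $V(\pt,\pb')$ and $V(\pt',\pb)$ are each adjacent to both. By Proposition~\ref{data}(b), their gains sum to at least the sum of the given gains. So one of them has positive gain.

From now on the moves are $V=V(\pt,\pb)$ and $H=H(\pl,\pr)$, with gains $\alpha$ and $\beta$.

\emph{Case 2: they have two common base points.} Up to symmetry they are $(x,xy)$ and $(xy,y)$. These are adjacent, by the first identity of \eqref{five}.

\emph{Case 3: they have no common base point.} If neither is monomial, Lemma~\ref{hexagon} gives the path
$$V,\quad VH',\quad VH'V'',\quad HV',\quad H.$$
By \eqref{estimate}, its interior vertices have height at most $h-\alpha-\beta$.

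If $V$ is monomial, the left and right sides each contain one of its base points. By \eqref{side}, $\mu(\pl)+\mu(\pr)\le2n-\mu(\pt)-\mu(\pb)$, so $n'\le n-\alpha-\beta<n$. The horizontal move with the same base points as $V$ then has gain $\alpha+n-n'>0$. It is linked to $V$ and to $H$ by Cases 2 and 1. The case where $H$ is monomial is symmetric.

\emph{Case 4: they have one common base point}, say $\pt=\pr=\pc=(\infty,\infty)$. Using Case~1, we may assume that $\pl$ has the largest multiplicity $w_1$ on the left side, and that $\pb$ has the largest multiplicity $w_2$ on the bottom. By Case~2 we may assume that $\pl\neq\pb$. Each of them is either $(0,0)$ or not a corner.

Suppose that a point $\pt'\ne\pc$ of the top has $\mu(\pt')>n-w_2$. Then $V(\pt',\pb)$ is a move of positive gain, linked to $V$ by Case~1 and to $H$ by Case~3. The right side is symmetric. So we may assume that
\begin{equation}
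\label{topright}
\mu(p)\le n-w_2\ \text{ on the top},\qquad\mu(p)\le n'-w_1\ \text{ on the right}\qquad(p\neq\pc).
\end{equation}

Consider the circumscribed pentagon and the point $O=(w_1,w_2)$. Putting $\eta=n+n'-\mu(\pc)-w_1-w_2$, we have
$$\begin{array}{c|ccccc}
\text{side}&\text{left}&\text{top}&\text{diagonal}&\text{right}&\text{bottom}\\ \hline
\text{length}&n&w_1-\beta&\mu(\pc)&w_2-\alpha&n'\\
e_v&w_1&\eta+\beta&\eta&\eta+\alpha&w_2
\end{array}$$

Suppose that $\pb=(0,0)$. If $H(\pb,\pc)$ has positive gain, we conclude by Cases 1 and 2. Otherwise $w_2\le n'-\mu(\pc)=w_1-\beta$. Also $w_1+w_2\le n$ by \eqref{side}, which means that $w_1-\beta\le\eta$. The case $\pl=(0,0)$ is symmetric. So we may assume that
\begin{equation}
\label{origin}
\text{if $\pl$ or $\pb$ is $(0,0)$, the top and right sides of the pentagon have length at most $\eta$.}
\end{equation}

\emph{Case 4a: some point $p$ of the diagonal side has $\gamma=\mu(p)-\eta>0$.} By \eqref{side} and \eqref{origin}, if $p$ is a corner, then neither $\pl$ nor $\pb$ is. After exchanging $x$ and $y$ if necessary, we may therefore assume that $\pl$ is not a corner and that $p$ is not the upper end of the diagonal.

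By Proposition~\ref{data}(c), $p$ becomes for $X^H$ a point $\tilde p\ne(0,\infty)$ of the top side, with the same multiplicity. The move $V_1=V(\tilde p,\pb^H)$ has gain
$$\mu(p)+w_2-(n-\beta)=\gamma$$
at $X^H$, while $H^{-1}$ has gain $-\beta$. Neither move is monomial. They have no common base point, as the only corner among the base points of $H^{-1}$ is $(0,\infty)$.

Apply Lemma~\ref{hexagon} to $V_1$ and $H^{-1}$. The move $H^{-1}$ carries $\tilde p$ to $\pc$ and $\pb^H$ to $\pb$, so the move called $V'$ in that lemma is $V$. We obtain a path
$$H,\quad HV_1,\quad HV_1H',\quad HV_1H'V'',\quad V.$$
By \eqref{estimate}, its interior vertices have heights at most $h-\beta-\gamma$, $h-2\gamma$ and $h-\alpha-\gamma$.

\emph{Case 4b: all points of the diagonal side have multiplicity at most $\eta$.} Then $\eta\geq0$, and by \eqref{topright} Lemma~\ref{noether} applies. Assume by symmetry that $\alpha>0$. The right and bottom sides have $e_v>0$, so two of the other three have $e_v=0$ and length~$1$.

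If the left side is one of them, then $n=1$ and $w_1=0$. The top then has length $0$, so the diagonal has length $1$ and $n'=1$. This contradicts $h\geq3$. So the two sides are the top and the diagonal. Hence $\eta=0$ and $w_1,w_2>0$. By \eqref{origin}, neither $\pl$ nor $\pb$ is a corner.

After rescaling, $V=[x]^{-1}$ and $H=[y]$. Conjugating \eqref{five} by $\rho^2$ gives $[y^{-1}][x][y][x^{-1}]=[x^{-1}]^{-1}\rho^{-1}$, so
$$V,\quad V[y^{-1}]^{-1},\quad H[x^{-1}],\quad H$$
is a path. By Lemma~\ref{transport}, the base points of $[x^{-1}]$ have multiplicities $w_1-\beta$ and $w_2$ for $X^H$. Thus $H[x^{-1}]$ has height $h+\eta-w_1<h$. In the same way, $V[y^{-1}]^{-1}$ has height $h+\eta-w_2<h$.
\end{proof}

It remains to treat the smallest heights.

\begin{lemma}
\label{low}
Take $X=x$. If a path starts at $N$, has all its vertices of height at most $2$, and ends at a vertex $gN$ of height $1$, then $g\in JN$.
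\end{lemma}
\begin{proof}
By Proposition~\ref{data}(a), left multiplication by $\tilde J=\langle J,T,\rho^2\rangle$ preserves heights. Put
$$K_0^+=[y]s(x),\quad K_0^-=[y^{-1}]^{-1}s(x)^{-1},\quad K_1^+=[y][x^{-1}],\quad K_1^-=[y^{-1}]^{-1}[x^{-1}]^{-1}.$$
Up to powers of $q$ in the coefficients, $x^{K_i^\pm}=x+y^{\pm1}+ixy^{\pm1}$ for $i=0,1$. By \eqref{five},
\begin{equation}
\label{K}
K_0^+=K_0^-\rho^{-1},\qquad K_1^+=[x]^{-1}K_1^-\rho^{-1}.
\end{equation}

Let $S$ be the set of vertices $jwN$, where $j\in\tilde J$ and $w$ is $1$, a horizontal move, or some $K_i^\pm$. For $w\neq1$, Proposition~\ref{data}(e) gives all the data of $x^w$, and $n=n'=1$. So the vertices of height $1$ in $S$ lie in $\tilde JN=JN$. It suffices to show that every neighbour of height at most $2$ of such a $w$ lies in $S$. This is clear for $w=1$. For $w\ne1$, the move leading to the neighbour must have a base point of positive multiplicity.

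Let $w=H$ be a horizontal move. The points of the square with positive multiplicity are the base points of $H^{-1}$. If a horizontal move $H_1$ uses one of them, then $HH_1$ is a horizontal move or lies in $T$. A vertical move $V$ can only use one which is a corner. Up to $T$ and conjugation by $\rho^2$, there are two possibilities.
\begin{itemize}
\item $H=s(y)^{\pm1}$. Then $V$ shares a base point with $s(x)^{\pm1}$, so $s(x)^{\mp1}V$ is a vertical move or lies in $T$. By \eqref{five}, $HV=s(x)^{\mp1}\rho^{\mp1}\big(s(x)^{\mp1}V\big)$ is a vertex of $S$.
\item $H=[y]$ or $H=[y^{-1}]^{-1}$. The corner is $(0,\infty)$ or $(0,0)$ respectively. After rescaling $x$, the product $HV$ is one of the $K_i^\pm$.
\end{itemize}

Now let $w=K_i^\pm=HV$. Exactly one point of the top and bottom sides has positive multiplicity. It is the base point of $V^{-1}$ on the same side as the corner just named. If a vertical move $V_1$ uses it, then $VV_1$ lies in $T$ or is again a move based at that corner. So $wV_1$ is in $S$. By \eqref{K}, the horizontal neighbours of $K_i^\pm$ are $\tilde J$-translates of vertical neighbours of $K_i^\mp$.
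\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\pi(g)=1$, and take $X=x$. The vertices $N$ and $gN$ have height $1$. Among the paths joining them, choose one whose maximal height is least, and which attains it as few times as possible.

Suppose that this maximum is at least $3$, and let $g_0N$ be the last vertex attaining it. Apply Lemma~\ref{peak} to the coordinate $x^{g_0}$ and to the moves leading to the two neighbours on the path. We can then replace $g_0N$ by vertices of smaller height, contrary to our choice. So the maximum is at most $2$. Lemmas~\ref{low} and~\ref{JN} give $g=1$. Thus $\pi$ is injective.

It remains to check that $\pi$ is onto. Let $(X,Y)$ represent an element of $\Gamma_q$. Multiplying by an element of $\pi(\G)$, we may assume that $X$ has minimal height in its orbit. No move has positive gain. So Lemma~\ref{noether} applies to the rectangle and to $O=(w_1,w_2)$, where $w_1,w_2$ are the largest multiplicities on the left and on the bottom.

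Suppose that the two sides $v_1,v_2$ which it provides are adjacent, say the left and the bottom. Then $\Delta$ is the unit square, or the triangle obtained by removing its vertex $(1,1)$. Each of its other edges carries a point of multiplicity $1$. In both cases some point $\pt$ of the top side has multiplicity $1$, and $V(\pt,(0,0))$ has gain $0$. After this move, the corner $(0,\infty)$ and a non-corner point of the right side both have multiplicity $1$, by Lemma~\ref{transport} and Proposition~\ref{data}(c). They give a move of positive gain, a contradiction.

So the two sides are opposite, and after a rotation $n=0$. If $q=1$, then $X\in k(x)$. The invariance of $\omega$ gives $y\,\partial_yY/Y=X/(xX')$. The right-hand side is a residue of $\partial_yY/Y$, hence an integer $e$. Then $Y=f(x)y^e$, so $e=\pm1$ and $X=\gamma x^{e}$. This element lies in $\pi(\G)$.

If $q\ne1$, then $F(X,\lambda)\cong A/A(x-c)$. By the proof of Proposition~\ref{data}(d), $c=(\lambda/\gamma)^{\pm1}$. Put $X_1=\gamma x^{\pm1}$. The module $B/B(X-\lambda)$ is obtained by extension of scalars from the $k(\lambda)\otimes D_q$-module $D_q$, on which $\lambda$ acts by right multiplication by $X$. The same holds for $X_1$, and the two extensions are isomorphic. These modules are finitely presented, so there is already a non-zero homomorphism over $k(\lambda)$. It is right multiplication by some $z\in D_q^*$, so $X$ is conjugate to $X_1$. We may thus assume that $X=x$. Then $Yy^{-1}$ commutes with $x$, and $(X,Y)=(x,f(x)y)$.
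\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
The normal closure of $(qx,y)$ in $\Gamma_1$ contains all the maps $(q^ix,q^jy)$. Killing them identifies $[qm]$ with $[m]$, by \eqref{R1}. This turns the presentation for $k^*$ into the one for $k^*/q^\Z$, which proves (i).

The presentation depends only on the abstract group $\Lambda$. For $k=\mathbb{C}$, this group is divisible, has torsion subgroup $(\mathbb{Q}/\Z)^2$, and has the cardinality of the continuum. These properties determine it, which proves (ii).

In the group presented in (iii), the $c_z$ form a normal subgroup which maps isomorphically onto the inner automorphisms. The quotient by this subgroup is $\G$. So (iii) follows from Theorem~\ref{main}.
\end{proof}

\section{Conclusion}
The two transformations used in~\cite{Dousse} to lower the order of a $q$-difference equation satisfy, up to inner automorphisms, no relations other than the obvious ones and the pentagon identity. We do not know whether the elementary automorphisms of $D_q$ satisfy further relations among themselves whose derivation requires inner automorphisms as additional generators. Over a field which is not algebraically closed, conjugate base points have to be moved together, and the induction would need to be modified.

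\begin{thebibliography}{99}

\bibitem{AD} J. Alev and F. Dumas, \emph{Automorphismes de certains compl\'et\'es du corps de Weyl quantique}, Collect. Math. \textbf{46} (1995), 1--9.

\bibitem{AC} V. A. Artamonov and P. M. Cohn, \emph{The skew field of rational functions on the quantum plane}, J. Math. Sci. \textbf{93} (1999), 824--829.

\bibitem{BK} A. Belov-Kanel and M. Kontsevich, \emph{Automorphisms of the Weyl algebra}, Lett. Math. Phys. \textbf{74} (2005), 181--199.

\bibitem{Blanc1} J. Blanc, \emph{Simple relations in the Cremona group}, Proc. Amer. Math. Soc. \textbf{140} (2012), 1495--1500.

\bibitem{Blanc2} J. Blanc, \emph{Symplectic birational transformations of the plane}, Osaka J. Math. \textbf{50} (2013), 573--590.

\bibitem{Dousse} J. Dousse, \emph{A generalisation of a partition theorem of Andrews to overpartitions}, arXiv preprint, May 2014.

\bibitem{FK} L. D. Faddeev and R. M. Kashaev, \emph{Quantum dilogarithm}, Modern Phys. Lett. A \textbf{9} (1994), 427--434.

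\bibitem{Fryer} S. Fryer, \emph{The $q$-division ring and its fixed rings}, J. Algebra \textbf{402} (2014), 358--378; arXiv:1310.5071.

\bibitem{Iskovskikh} V. A. Iskovskikh, \emph{Proof of a theorem on relations in the two-dimensional Cremona group}, Russian Math. Surveys \textbf{40} (1985), no. 5, 231--232.

\bibitem{Katz} N. M. Katz, \emph{Rigid local systems}, Ann. of Math. Studies 139, Princeton University Press, 1996.

\bibitem{MP} J. C. McConnell and J. J. Pettit, \emph{Crossed products and multiplicative analogues of Weyl algebras}, J. London Math. Soc. \textbf{38} (1988), 47--55.

\bibitem{PS} M. van der Put and M. F. Singer, \emph{Galois theory of difference equations}, Lecture Notes in Math. 1666, Springer, 1997.

\bibitem{Rains} E. M. Rains, \emph{The birational geometry of noncommutative surfaces}, arXiv:1907.11301.

\bibitem{Sabbah} C. Sabbah, \emph{Syst\`emes holonomes d'\'equations aux $q$-diff\'erences}, in: $D$-modules and microlocal geometry (Lisbon, 1990), de Gruyter, 1993, 125--147.

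\bibitem{SY} H. Sakai and M. Yamaguchi, \emph{Spectral types of linear $q$-difference equations and $q$-analog of middle convolution}, Int. Math. Res. Not. (2017), 1975--2013.

\bibitem{Tate} J. Tate, \emph{Residues of differentials on curves}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{1} (1968), 149--159.

\bibitem{Usnich} A. Usnich, \emph{Symplectic automorphisms of $\mathbb{CP}^2$ and the Thompson group $T$}, arXiv:math/0611604.

\end{thebibliography}

\end{document}
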